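\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathbf M}
\newcommand{\II}{\mathbf I}
\newcommand{\DD}{\mathbf D}
\newcommand{\bs}{\bar\sigma}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
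\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\title[An anisotropic monotonicity formula]{A monotonicity formula for varifolds with bounded anisotropic first variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a monotonicity formula for varifolds with bounded first variation with respect to an anisotropic integrand, in every dimension and codimension. The monotone quantity is explicit, and it is comparable to a moment of the density ratio taken over the centre of the ball. The formula holds if and only if the integrand satisfies the rank part of the atomic condition. Its remainder dominates Jones' square function. We deduce a quantitative rectifiability theorem, and a bound strictly below the dimension of the varifold for the set of points where it stays away from planes. We also show that convexity of the integrand suffices for the formula only in dimension one and in codimension one.
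\end{abstract}

\maketitle

\section{Introduction}

Allard's monotonicity formula \cite{All72} says that, if a $d$-varifold $V$ in $\R^n$ is stationary for the area, then its density ratio
\[
\Theta(x,r):=\frac{\|V\|(B_r(x))}{\omega_d r^d}
\]
is nondecreasing in $r$, at a rate which measures how far $V$ is from a cone. Rectifiability, density bounds and estimates on the size of singular sets all descend from it, as do their quantitative forms \cite{NV}. Allard also showed that this formula is peculiar to the area and its linear images \cite{All74}. Its absence is the main difficulty in the theory of anisotropic surface energies; see \cite{DR} for an account, and \cite{Pham} for a formula that holds under a sign condition.

To be precise, let $1\le d<n$, let $\Omega\subset\R^n$ be open and let $F:\Omega\times G(n,d)\to(0,\infty)$ be of class $C^1$. The first variation of the energy $\int F\,dV$ is
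\begin{equation}\label{eq:fv}
\delta_FV(g)=\int\big[d_xF(x,T)\cdot g(x)+B_F(x,T):Dg(x)\big]\,dV(x,T),\qquad g\in C^1_c(\Omega,\R^n),
\end{equation}
where $B_F(x,T)$ is an $n\times n$ matrix, described in Section~\ref{s:not}. We call $F$ \emph{autonomous} if it does not depend on $x$.

\begin{question}
Is there a substitute for the density ratio which is monotone for anisotropic integrands, and whose growth controls the geometry of the varifold?
\end{question}

We show that there is, provided that the centre $x$ is averaged instead of being kept fixed. The right hypothesis is the first half of the atomic condition of De~Philippis, De~Rosa and Ghiraldin \cite{DDG}.

\begin{definition}
For a probability measure $\lambda$ on $G(n,d)$ set $A_x(\lambda):=\int B_F(x,T)\,d\lambda(T)$. The integrand $F$ satisfies the \emph{rank condition} at $x$ if $\rank A_x(\lambda)\ge d$ for every $\lambda$. It satisfies the \emph{atomic condition} at $x$ if, in addition, equality occurs only when $\lambda$ is a Dirac mass.
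\end{definition}

Let $F$ be autonomous, let $L:=\max|B_F|$ and let $\rho_r(x):=(2\pi r^2)^{-n/2}e^{-|x|^2/2r^2}$. For a nonzero varifold $V$ of finite mass in $\R^n$ and for $p>0$ we put
\[
u_r:=\rho_r*\|V\|,\qquad \bs_r(x):=\frac1{u_r(x)}\int\rho_r(x-y)B_F(T)\,dV(y,T),
\]
and
\begin{equation}\label{eq:M}
\MM_p(r):=r^{p(n-d)}\int_{\R^n}u_r^{1+p}\Big(1-\frac{|\bs_r|^2}{2L^2}\Big)\,dx .
\end{equation}
Up to factors depending only on $n$ and $p$, this is the $p$-th moment of the density ratio (Lemma~\ref{l:comp}):
\[
\MM_p(r)\simeq\II_p(r):=\int\Theta(x,r)^p\,d\|V\|(x).
\]
Our main result is the following.

\begin{theorem}\label{t:main}
Let $F\in C^1(G(n,d))$ be positive.
\begin{itemize}
\item[(i)] Suppose that $F$ satisfies the rank condition. There is $p_0\in(0,\frac1{2d}]$ and, for each $p\in(0,p_0]$, a constant $C$ with the following property. For every nonzero $d$-varifold $V$ in $\R^n$ with finite mass and finite first variation, the function
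\[
r\longmapsto \MM_p(r)^{\frac1{1+p}}+C\,r^{1-\frac{dp}{1+p}}\,|\delta_FV|(\R^n)
\]
is nondecreasing on $(0,\infty)$. If $|\delta_FV|\le\Lambda\|V\|$, then $e^{C\Lambda r}\MM_p(r)$ is nondecreasing as well.
\item[(ii)] If $F$ violates the rank condition, there is a compactly supported $V$ with finite first variation such that $\MM_p(r)\to\infty$ as $r\to0$, for every $p>0$.
\end{itemize}
\end{theorem}

As for the area, much of the information is in the remainder. It dominates the $L^2$ version of the flatness numbers of Jones \cite{Jones},
\[
\beta(x,r)^2:=\inf_{\Pi}\frac1{\|V\|(B_r(x))}\int_{B_r(x)}\frac{\dist(y,\Pi)^2}{r^2}\,d\|V\|(y),
\]
where $\Pi$ runs over affine $d$-planes, and $\beta:=0$ if the ball has no mass. The next statement assumes no rectifiability, no doubling property and no bound on the density.

\begin{theorem}\label{t:beta}
Let $F\in C^1(\Omega\times G(n,d))$ be positive and satisfy the rank condition at every point, and let $K\subset\Omega$ be compact. There are positive constants $p,c,C,R_0$, depending only on $F$ and $K$, such that the following holds whenever $V$ is a $d$-varifold in $\Omega$ and $\delta_FV$ is a Radon measure.
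\begin{itemize}
\item[(i)] For all $x_0\in K$ and $R\le R_0$,
\begin{multline*}
\int_{B_R(x_0)}\int_0^R\beta(x,r)^2\,\Theta(x,r)^p\,\frac{dr}r\,d\|V\|(x)\\
\le CR^{-dp}\Big(\|V\|(B_{3R}(x_0))+R\,|\delta_FV|(B_{3R}(x_0))\Big)^{1+p}.
\end{multline*}
\item[(ii)] For every $\delta\in(0,1)$,
\[
\dim_{\HH}\Big\{x\in K:\ \limsup_{r\to0}\Theta(x,r)>0,\ \ \liminf_{r\to0}\beta(x,r)>\delta\Big\}\le d-c\,\delta^2 .
\]
\end{itemize}
If $F$ is autonomous, then $p,c,C$ depend only on $F$, and \textup{(i)} holds whenever $B_{3R}(x_0)\subset\Omega$.
\end{theorem}

It is proved in \cite{DDG} that, under the atomic condition, the part of $V$ with positive lower density is rectifiable; see \cite{ADHR} for general linear constraints. These results come from blow-up at almost every point. They give no information at a definite scale, and no bound on the dimension of the exceptional set. Theorem~\ref{t:beta} supplies both. We single out two consequences.

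\begin{corollary}\label{c:main}
Let $F$ be autonomous.
\begin{itemize}
\item[(i)] Suppose that $F$ satisfies the rank condition. Let $V$ be a $d$-varifold in $\R^n$ such that $\Lambda^{-1}\le\Theta(x,r)\le\Lambda$ and $|\delta_FV|(B_r(x))\le\Lambda r^{d-1}$ for all $x\in\spt\|V\|$ and $r>0$. Then $\spt\|V\|$ is uniformly rectifiable in the sense of David and Semmes, with constants depending only on $F$ and $\Lambda$.
\item[(ii)] Suppose that $F\in C^2$ satisfies the quadratic exposed condition recalled in Section~\ref{s:not}. For every $\eta>0$ there is $\varepsilon=\varepsilon(F,\eta)>0$ such that every integral varifold with $\delta_FV=0$ in $\Omega$ satisfies
\[
\dim_{\HH}\Big\{x\in\Sing V:\ \limsup_{r\to0}\Theta(x,r)<2-\eta\Big\}\le d-\varepsilon .
\]
\end{itemize}
\end{corollary}

The hypothesis on $F$ in (ii) is that of the regularity theorem of De~Rosa, Firester and Tsiamis \cite{DFT}, which shows that this set is $\HH^d$-null.

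Theorem~\ref{t:main} also yields, in a few lines, the anisotropic Michael--Simon inequality; see \eqref{eq:MS}. That inequality is not new. It was obtained for surfaces in $\R^3$ and integrands near the area in \cite{DP}, for a class containing all convex integrands of codimension one in \cite{FT}, and under the rank condition in \cite{DGPR}. It has been used so far as a replacement for monotonicity. Here it is a consequence of monotonicity, as it is for the area.

\medskip
One would like to know when the rank condition follows from convexity, a problem that goes back to \cite{DDG}. Call $F$ \emph{convex} if $F(T)=\|\xi_T\|$ for some norm on $\Lambda_d\R^n$, where $\xi_T$ is a unit simple $d$-vector spanning $T$.

\begin{theorem}\label{t:convex}
If $d=1$ or $d=n-1$, every convex integrand of class $C^1$ satisfies the rank condition. If $2\le d\le n-2$, there is an inner product on $\Lambda_d\R^n$ whose integrand violates it.
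\end{theorem}

The new case is $n-d=2$. Jakimiuk, Kolasi\'nski and Le\'sniak \cite{JKL} found examples for $n-d\ge3$ and left that case open. The positive part is essentially contained in \cite{DDG,FT}.

\medskip
We close with the idea of the proof of Theorem~\ref{t:main}. Under the heat flow, $\int u_r^{1+p}$ decreases at a rate given by a weighted integral of $|\nabla\log u_r|^2$. We have to show that at most $n-d$ directions contribute to it. Along the rows of $\bs_r$, which span at least $d$ directions, stationarity bounds $\nabla\log u_r$ by $\nabla\bs_r$. Each remaining direction contributes no more than it does for a plane, by the inequality $D^2\log u_r\ge-r^{-2}\Id$. The splitting between the two kinds of directions depends on the point, and this produces errors that are linear in $\nabla\bs_r$. Such errors cannot be summed over scales. The main point, Lemma~\ref{l:key}, is that after integration they are either quadratic in $\nabla\bs_r$ or absorbed by the flatness term. The quadratic ones carry a factor $p$, and for small $p$ they are paid for by the concavity of the last factor in \eqref{eq:M}.

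Heat-flow estimates for measures under a first order constraint are due to Gennaioli and Rindler \cite{GR}. They underlie \cite{DGPR} and \cite{FT}, and the latter paper also uses concave barriers. Heat-flow monotonicity of $L^q$ norms is familiar from \cite{CLL,BCT}. The bound on $D^2\log u_r$ is the Euclidean case of Hamilton's inequality \cite{Ham}, and \eqref{eq:null} below is the null Lagrangian behind the integral formulas for foliations, as in \cite{Wal}.

The exponent $p_0$ that we obtain is small. The formula therefore gives neither a density bound nor a tangent cone at a prescribed point, and it does not decide the optimal dimension of the singular set of minimizers, a question recorded in \cite{DR}.

\section{Notation and preliminary results}\label{s:not}

We write $B_r(x)$ for open balls, $A^*$ for the transpose of a matrix, $A:B=\sum A_{ij}B_{ij}$ and $|A|^2=A:A$. The singular values of $A$ are $s_1(A)\ge s_2(A)\ge\dots$; they are $1$-Lipschitz functions of $A$. The divergence of a matrix field is taken row by row. Planes are identified with the orthogonal projections onto them. A set is \emph{$r$-separated} if any two of its points are at distance greater than $r$.

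\subsection{Varifolds and matrix-valued measures}
A $d$-varifold in $\Omega$ is a Radon measure $V$ on $\Omega\times G(n,d)$. We disintegrate it as $V=\|V\|\otimes\lambda_x$, with $\lambda_x$ probability measures on $G(n,d)$. The set $\Sing V$ consists of the points of $\spt\|V\|$ near which $V$ is not a constant multiple of a $C^1$ submanifold.

By \cite[Appendix A]{DDG}, the matrix in \eqref{eq:fv} is continuous in $(x,T)$ and has the form $B_F=F\,T+T^\perp M\,T$ for some matrix $M=M(x,T)$. In particular
\begin{equation}\label{eq:B}
\Ker B_F(x,T)=T^\perp,\qquad T\,B_F(x,T)=F(x,T)\,T,\qquad \tr B_F(x,T)=d\,F(x,T).
\end{equation}
If $\sigma(x):=A_x(\lambda_x)$, then \eqref{eq:fv} reads
\begin{equation}\label{eq:divV}
\Div(\sigma\|V\|)=-\delta_FV+\Big(\int d_xF(x,T)\,d\lambda_x(T)\Big)\|V\| .
\end{equation}

An autonomous $F$ satisfies the \emph{quadratic exposed condition} of \cite{JKL} if there are $c>0$ and matrices $N(S)$ of unit norm such that $N(S)S=0$ and $B_F(T):N(S)\ge c|T-S|^2$ for all $S,T\in G(n,d)$. This condition implies the atomic condition, and it holds in a $C^2$ neighbourhood of the area \cite{JKL}. The next two results are used only for Corollary~\ref{c:main}(ii).

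\begin{theorem}[{\cite[Theorem 1.1]{DFT}}]\label{t:eps}
Let $F\in C^2(G(n,d))$ satisfy the quadratic exposed condition. There is $\varepsilon_0>0$ such that $0\notin\Sing V$ whenever $V$ is integral in $B_1$, $\delta_FV=0$ and, for some $S\in G(n,d)$,
\[
|\Theta(0,\tfrac12)-1|+\int_{B_{1/2}\times G(n,d)}|T-S|^2\,dV\le\varepsilon_0 .
\]
\end{theorem}

\begin{lemma}[{\cite[Lemma 3.2]{DDG}, after \cite{All86}}]\label{l:const}
Let $F$ be autonomous. Let $V_k$ be $d$-varifolds supported in a fixed compact subset of $B_1$, with bounded masses and first variations, and suppose that $\int|T-S|\,dV_k\to0$. Then a subsequence of the orthogonal projections of $\|V_k\|$ to $S$ converges in total variation on $S\cap B_{1/4}$.
\end{lemma}

The monotonicity formula depends only on \eqref{eq:divV}, so we prove it in the following setting. Fix $0<s_0\le L$ and a compact convex set $\KK$ of $m\times n$ matrices such that
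\begin{equation}\label{eq:K}
|A|\le L\quad\text{and}\quad s_d(A)\ge s_0\qquad\text{for all }A\in\KK .
\end{equation}
A pair $(\mu,\sigma)$ is \emph{admissible} if $\mu$ is a nonzero finite positive measure on $\R^n$, the map $\sigma:\R^n\to\KK$ is Borel, and
\[
h:=\Div(\sigma\mu)
\]
is a finite measure. We write $\|h\|:=|h|(\R^n)$, and we define $\Theta$, $\beta$, $\II_p$ and $\MM_p$ as before, with $\mu$ in place of $\|V\|$ and $\bs_r:=\rho_r*(\sigma\mu)/u_r$. Throughout, $q:=1+p$.

\subsection{Gaussian averages}
Fix an admissible pair. We set $t=r^2$ and drop the subscript $r$, so that $u$ and $u\bs$ solve the equation $2\partial_t=\Delta$. For a function $\varphi$ of the variable $y$ put
\[
\av{\varphi}(x):=\frac1{u(x)}\int\varphi(y)\rho_r(x-y)\,d\mu(y).
\]
Thus $\bs=\av\sigma\in\KK$. We also put
\[
f:=\log u,\qquad \bar y:=\av y,\qquad z:=\frac{y-\bar y}t,\qquad \Gamma:=\av{z\otimes z},\qquad H:=\frac{\rho_r*h}u .
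\]

\begin{lemma}\label{l:calc}
The following identities hold:
\begin{gather}
\nabla f=\frac{\bar y-x}t,\qquad D^2f=\Gamma-\frac{\Id}t,\qquad \partial_{ij}\bs=\av{(\sigma-\bs)z_iz_j},\label{eq:calc}\\
\bs\,\nabla f=H-\Div\bs .\label{eq:constraint}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is immediate. It gives $\nabla_x\log\big(\rho_r(x-y)/u(x)\big)=z$, so that $\partial_i\av\varphi=\av{\varphi z_i}$. Taking $\varphi=y$ we get $D\bar y=t\Gamma$, which is the second identity, and $\partial_jz_i=-\Gamma_{ij}$. Hence
\[
\partial_{ij}\bs=\partial_j\av{\sigma z_i}=\av{\sigma z_iz_j}-\bs\,\Gamma_{ij}.
\]
Finally, \eqref{eq:constraint} is the equation $\Div(u\bs)=\rho_r*h$ divided by $u$.
\end{proof}

By the same computation and H\"older's inequality, any product of derivatives of $f$ and $\bs$ is bounded by $C\av{(1+|x-y|)^k}$ for some $k$, locally uniformly in $t>0$. Since $u$ is bounded and $u\av{(1+|x-y|)^k}\in L^1(\R^n)$, such a product becomes integrable when multiplied by $u^q$. This justifies the integrations by parts below, and shows that $\MM_p$ is locally absolutely continuous and can be differentiated under the integral sign.

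\begin{lemma}\label{l:comp}
For every $p>0$ there is $C=C(n,p)$ such that $C^{-1}\II_p\le\MM_p\le C\,\II_p$.
\end{lemma}

\begin{proof}
The last factor in \eqref{eq:M} lies in $[\frac12,1]$, so we must compare $\int u^q$ with $r^{-np}\int\mu(B_r(y))^p\,d\mu(y)$. On one side, $u(x)\ge cr^{-n}\mu(B_{2r}(x))$ and
\[
\int\mu(B_{2r}(x))^q\,dx\ge\int\!\!\int_{B_r(x)}\mu(B_r(y))^p\,d\mu(y)\,dx=\omega_nr^n\int\mu(B_r(y))^p\,d\mu(y).
\]
On the other side, $\rho_r\le Cr^{-n}\rho_{2r}*\mathbf 1_{B_{r/2}}$. By Young's inequality $\int u^q\le Cr^{-nq}\int\mu(B_{r/2}(x))^q\,dx$, and
\[
\int\mu(B_{r/2}(x))^q\,dx=\int\!\!\int_{B_{r/2}(y)}\mu(B_{r/2}(x))^p\,dx\,d\mu(y)\le Cr^n\int\mu(B_r(y))^p\,d\mu(y).\qedhere
\]
\end{proof}

\section{Intermediate lemmata}\label{s:lem}

This section contains three steps. We select the directions controlled by the equation in Lemma~\ref{l:P}, we estimate the dissipation of the heat flow in Lemma~\ref{l:key}, and we compare the remainder with $\beta$ in Lemma~\ref{l:beta}.

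We fix an admissible pair and $p\in(0,1]$. In this section constants depend only on $m,n,s_0,L$; in particular they do not depend on $p$. We write
\[
w:=u^q,\qquad \psi:=1-\frac{|\bs|^2}{2L^2}\in\big[\tfrac12,1\big],\qquad E:=|\nabla\bs|^2+|\nabla f||H| ,
\]
and note that $\nabla w=qw\nabla f$ and $|\nabla\psi|\le C|\nabla\bs|$.

Choose $g\in C_c^\infty((0,\infty))$ with $0\le g(s)\le s^{-1/2}$ for all $s>0$ and $g(s)=s^{-1/2}$ on $[s_0^2,L^2]$, and extend it by zero. Define
\[
W:=g(\bs\bs^*)\,\bs,\qquad P:=W^*W,\qquad Q:=\Id-P .
\]

\begin{lemma}\label{l:P}
The symmetric matrix $P$ has its eigenvalues in $[0,1]$, and at least $d$ of them equal $1$. Moreover
\begin{equation}\label{eq:tang}
|\nabla W|+|\nabla P|\le C|\nabla\bs|,\qquad |W\nabla f|^2\le CE .
\end{equation}
\end{lemma}

\begin{proof}
The singular values of $W$ are the numbers $s_ig(s_i^2)$, where $s_i=s_i(\bs)$. They lie in $[0,1]$, and by \eqref{eq:K} they equal $1$ for $i\le d$. The map $X\mapsto g(X)$ is smooth on symmetric matrices, as one sees by writing it as a Fourier integral of $e^{i\tau X}$. So $W$ is a smooth function of $\bs$, which gives the first bound. By \eqref{eq:constraint} we have $|W\nabla f|\le C|\nabla\bs|+C|H|$. Since also $|W\nabla f|\le|\nabla f|$,
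\[
|W\nabla f|^2\le C|W\nabla f||\nabla\bs|+C|\nabla f||H| ,
\]
and the second bound follows from Young's inequality.
\end{proof}

\begin{lemma}\label{l:key}
There is a constant $C_0$ such that
\[
J:=\int w\big(q\psi|\nabla f|^2+2\nabla f\cdot\nabla\psi\big)\le\int w\Big(\psi\,\frac{\tr Q}t-\frac14\,Q:\Gamma\Big)+C_0\int wE .
\]
\end{lemma}

\begin{proof}
Inserting $\Id=P+Q$ we find
\[
J=J_1+\int\psi\,\nabla w\cdot Q\nabla f+\frac2q\int\nabla w\cdot Q\nabla\psi ,
\]
where, by \eqref{eq:tang},
\[
J_1:=\int w\big(q\psi|W\nabla f|^2+2\,W\nabla f\cdot W\nabla\psi\big)\le C\int wE .
\]
We integrate the second term by parts. As $\Div Q=-\Div P$,
\[
\int\psi\,\nabla w\cdot Q\nabla f=-\int w\psi\,Q:D^2f-\frac1q\int\nabla w\cdot Q\nabla\psi+\frac1q\int\psi\,\nabla w\cdot\Div P .
\]
By \eqref{eq:calc} we arrive at
\begin{equation}\label{eq:J}
J=\int w\psi\Big(\frac{\tr Q}t-Q:\Gamma\Big)+J_1+\frac{J_2+J_3}q ,
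\end{equation}
with
\[
J_2:=\int\nabla w\cdot Q\nabla\psi,\qquad J_3:=\int\psi\,\nabla w\cdot\Div P .
\]
Both integrands are only linear in $\nabla\bs$.

\smallskip\noindent
\emph{Step 1: the term $J_2$.} We have
\[
J_2=\int w\big(-Q:D^2\psi+\Div P\cdot\nabla\psi\big),
\]
and $|\Div P\cdot\nabla\psi|\le CE$. By the last identity in \eqref{eq:calc},
\[
-L^2\,Q:D^2\psi=\av{\big(\bs:(\sigma-\bs)\big)\,z\cdot Qz}+\sum_{i,j}Q_{ij}\,\partial_i\bs:\partial_j\bs .
\]
Now $\bs:(\sigma-\bs)\le|\sigma|^2/4\le L^2/4$, while $z\cdot Qz\ge0$ has average $Q:\Gamma$. Therefore
\begin{equation}\label{eq:J2}
J_2\le\frac14\int w\,Q:\Gamma+C\int wE .
\end{equation}

\smallskip\noindent
\emph{Step 2: the term $J_3$.} Let $v_1,\dots,v_m$ be the rows of $W$, so that $P=\sum_kv_k\otimes v_k$. Set
\[
X:=\sum_k\big((\Div v_k)\,v_k-(v_k\cdot\nabla)v_k\big).
\]
Then
\begin{equation}\label{eq:null}
\Div P=2\sum_k(\Div v_k)\,v_k-X,\qquad \Div X=\sum_k\Big((\Div v_k)^2-\tr\big((Dv_k)^2\big)\Big),
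\end{equation}
because the second derivatives cancel in $\Div X$. In particular $|X|\le C|\nabla\bs|$ and $|\Div X|\le C|\nabla\bs|^2$. Integrating by parts only the term that contains $X$, we get
\[
J_3=2q\int w\psi\sum_k(\Div v_k)(v_k\cdot\nabla f)+\int w\big(\nabla\psi\cdot X+\psi\Div X\big).
\]
The numbers $v_k\cdot\nabla f$ are the components of $W\nabla f$, so \eqref{eq:tang} gives
\begin{equation}\label{eq:J3}
|J_3|\le C\int wE .
\end{equation}

We insert \eqref{eq:J2} and \eqref{eq:J3} in \eqref{eq:J}. Since $q\ge1$, $\psi\ge\frac12$ and $Q:\Gamma\ge0$, the lemma follows.
\end{proof}

The remainder in the monotonicity formula will be
\[
\DD(r):=\int e_r\,dx,\qquad e_r:=r^{p(n-d)}\,w\,\big(\tr P-d+t\,Q:\Gamma\big)\ge0 .
\]

\begin{lemma}\label{l:beta}
For every $r>0$ and every $r$-separated set $\{x_i\}$,
\begin{gather}
\sum_ir^{-dp}\mu(B_r(x_i))^q\,\beta(x_i,r)^2\le C\,\DD(r),\label{eq:bsum}\\
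\int\beta(x,r)^2\,\Theta(x,r)^p\,d\mu(x)\le C\,\DD(r).\label{eq:bint}
\end{gather}
\end{lemma}

\begin{proof}
Let $|x-a|<r$. Then $\rho_r(x-\cdot)\ge cr^{-n}$ on $B_r(a)$, and in particular $u(x)\ge cr^{-n}\mu(B_r(a))$. We claim that, at the point $x$,
\begin{equation}\label{eq:claim}
u\,\big(\tr P-d+t\,Q:\Gamma\big)\ge cr^{-n}\mu(B_r(a))\,\beta(a,r)^2 .
\end{equation}
If $\tr P-d\ge\frac12$, this holds because $\beta\le1$. Otherwise let $S$ be a $d$-plane on which $P$ is the identity. The other eigenvalues of $P$ add up to less than $\frac12$, so $Q\ge\frac12S^\perp$. Hence
\[
u\,t\,Q:\Gamma\ge\frac12\int\frac{\dist(y,\bar y+S)^2}{r^2}\,\rho_r(x-y)\,d\mu(y),
\]
and \eqref{eq:claim} follows on restricting the integral to $B_r(a)$.

Multiply \eqref{eq:claim} by $r^{p(n-d)}u^p$ and integrate over $x\in B_{r/2}(a)$. The result is
\[
r^{-dp}\mu(B_r(a))^q\,\beta(a,r)^2\le C\int_{B_{r/2}(a)}e_r\,dx .
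\]
Summing over the disjoint balls $B_{r/2}(x_i)$ gives \eqref{eq:bsum}. For \eqref{eq:bint}, divide by $\mu(B_r(a))$, integrate with respect to $d\mu(a)$ and use Fubini's theorem. This suffices because
\[
\int_{B_{r/2}(x)}\frac{d\mu(a)}{\mu(B_r(a))}\le1 ,
\]
as $B_r(a)\supset B_{r/2}(x)$ for all $a\in B_{r/2}(x)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Set $p_0:=\min\{\frac1{2d},\frac1{C_0L^2}\}$. From now on $p\in(0,p_0]$ is fixed, constants may depend on it, and
\[
\gamma:=1-\frac{dp}q\ge\frac12 .
\]

\begin{proposition}\label{p:mono}
For every admissible pair and almost every $r>0$,
\begin{equation}\label{eq:mono}
r\,\MM_p'(r)\ge\frac p4\,\DD(r)-C\,r^{1+p(n-d)}\,\|u_r\|_{L^q}^p\,\|\rho_r*h\|_{L^q}.
\end{equation}
Consequently $\MM_p(r)^{1/q}+Cr^\gamma\|h\|$ is nondecreasing and, for every $R>0$,
\begin{equation}\label{eq:int}
\sup_{r\le R}\MM_p(r)+\int_0^R\DD(r)\,\frac{dr}r\le C\Big(\MM_p(R)+R^{-dp}\big(R\|h\|\big)^q\Big).
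\end{equation}
If $|h|\le\Lambda\mu$, then $e^{C\Lambda r}\MM_p(r)$ is nondecreasing.
\end{proposition}

\begin{proof}
\emph{Step 1: the derivative.} Since $u$ and $u\bs$ solve the heat equation, we have $(2\partial_t-\Delta)\bs=2(\nabla f\cdot\nabla)\bs$. It follows that
\[
(2\partial_t-\Delta)w=-pq\,w|\nabla f|^2,\qquad (2\partial_t-\Delta)\psi=2\nabla f\cdot\nabla\psi+L^{-2}|\nabla\bs|^2 ,
\]
and hence
\[
(2\partial_t-\Delta)(w\psi)=L^{-2}w|\nabla\bs|^2-p\,w\big(q\psi|\nabla f|^2+2\nabla f\cdot\nabla\psi\big).
\]
We integrate over $\R^n$ and apply Lemma~\ref{l:key}. As $r\partial_r=2t\partial_t$ and $n-d-\tr Q=\tr P-d$,
\begin{align*}
r^{1-p(n-d)}\MM_p'(r)&=p(n-d)\int w\psi+\frac t{L^2}\int w|\nabla\bs|^2-p\,tJ\\
&\ge p\int w\Big(\psi\,(\tr P-d)+\frac t4\,Q:\Gamma\Big)\\
&\qquad+t\,\big(L^{-2}-pC_0\big)\int w|\nabla\bs|^2-pC_0\,t\int w|\nabla f||H| .
\end{align*}
The middle term is nonnegative by the choice of $p_0$. Thus
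\[
r\,\MM_p'(r)\ge\frac p4\,\DD(r)-C\,r^{2+p(n-d)}\int u^p|\nabla f|\,|\rho_r*h| .
\]

\smallskip\noindent
\emph{Step 2: the error.} By \eqref{eq:calc} and Jensen's inequality, $|\nabla f|\le t^{-1}\av{|x-y|^{1/p}}^p$. Since $|x|^{1/p}\rho_r(x)\le Cr^{1/p}\rho_{2r}(x)$, we obtain
\[
u_r^p\,|\nabla f|\le Cr^{-1}u_{2r}^p .
\]
The function $u_{2r}$ is the convolution of $u_r$ with a probability density, so $\|u_{2r}\|_{L^q}\le\|u_r\|_{L^q}$. H\"older's inequality now gives \eqref{eq:mono}.

\smallskip\noindent
\emph{Step 3: integration.} We have $\|u_r\|_{L^q}^q\le2r^{-p(n-d)}\MM_p(r)$. If $|h|\le\Lambda\mu$, then $|\rho_r*h|\le\Lambda u_r$, and \eqref{eq:mono} gives $\MM_p'\ge-C\Lambda\MM_p$. In general $\|\rho_r*h\|_{L^q}\le Cr^{-np/q}\|h\|$, and \eqref{eq:mono} becomes
\begin{equation}\label{eq:mono2}
r\,\MM_p'(r)\ge\frac p4\,\DD(r)-C\,r^\gamma\|h\|\,\MM_p(r)^{p/q}.
\end{equation}
Dividing by $qr\MM_p^{p/q}$ shows that $\MM_p^{1/q}+Cr^\gamma\|h\|$ is nondecreasing. Since $\gamma q=q-dp$, this bounds the supremum in \eqref{eq:int}. To bound the integral, insert that estimate in the last term of \eqref{eq:mono2} and integrate with respect to $dr/r$.
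\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1: sufficiency.} The matrices $A(\lambda)$ form a compact convex set $\KK$. Under the rank condition $s_d$ has a positive minimum on $\KK$, so \eqref{eq:K} holds. By \eqref{eq:divV} the pair $(\|V\|,\sigma)$ is admissible, with $h=-\delta_FV$. Proposition~\ref{p:mono} gives (i).

\smallskip\noindent
\emph{Step 2: necessity.} We localize the example of \cite{DDG}. Suppose that $A=A(\lambda)$ has rank $k<d$. By \eqref{eq:B} its trace is positive, so $k\ge1$. Let $Z$ be the $k$-plane spanned by the rows of $A$, let $\chi\ge0$ be a smooth cutoff function equal to $1$ on $B_1$, and set $V:=(\chi\,\HH^k\res Z)\otimes\lambda$. Only derivatives along $Z$ appear in $A:Dg$, so
\[
\delta_FV(g)=-\int_Zg\cdot A\nabla\chi\,d\HH^k .
\]
Thus the first variation is finite. On the other hand $\II_p(r)\ge cr^{(k-d)p}$ for small $r$, and Lemma~\ref{l:comp} gives (ii).
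\end{proof}

We record how the Michael--Simon inequality of \cite{DGPR} follows. Let $F$ and $V$ be as in Theorem~\ref{t:main}(i), and write $M:=\|V\|(\R^n)$ and $h=-\delta_FV$. By Fatou's lemma, Lemma~\ref{l:comp} and \eqref{eq:int},
\[
\int\liminf_{r\to0}\Theta(x,r)^p\,d\|V\|\le CR^{-dp}\big(M+R\|h\|\big)^q\qquad\text{for all }R>0 .
\]
Suppose that $V$ has density at least $1$ almost everywhere. Then the left side is at least $M$. Letting $R\to\infty$ shows that $h\ne0$, and the choice $R=M/\|h\|$ gives
\begin{equation}\label{eq:MS}
\|V\|(\R^n)^{\frac{d-1}d}\le C\,|\delta_FV|(\R^n).
\end{equation}
Next let $V$ be integral with $\delta_FV=0$ in $B_R(x)$, where $x\in\spt\|V\|$, and set $M(r):=\|V\|(B_r(x))$. For almost every $r<R$ the restriction of $V$ to $B_r(x)$ has first variation at most $CM'(r)$. By \eqref{eq:MS} we get $(M^{1/d})'\ge c$, and so
\begin{equation}\label{eq:lower}
\|V\|(B_r(x))\ge c\,r^d\qquad\text{for all }r\le R .
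\end{equation}

\section{Proof of Theorem \ref{t:beta} and Corollary \ref{c:main}}

\begin{proof}[Proof of Theorem \ref{t:beta}]
\emph{Step 1: localization and proof of} (i). By compactness there is $s_0>0$ such that $s_d(A_x(\lambda))\ge2s_0$ for all $x\in K$ and all $\lambda$. Choose $R_0\le1$ so that the closed $3R_0$-neighbourhood of $K$ lies in $\Omega$ and
\[
|B_F(y,T)-B_F(x,T)|\le s_0\qquad\text{whenever }x\in K,\ |y-x|\le3R_0 .
\]
For $x_0\in K$ let $\KK$ be the convex hull of the matrices $B_F(y,T)$ with $|y-x_0|\le3R_0$. Each of its elements is within distance $s_0$ of some $A_{x_0}(\lambda)$. So \eqref{eq:K} holds, with $s_0$ and $L$ independent of $x_0$. We take $p=p_0$.

Given $R\le R_0$, choose $\chi\in C_c^\infty(B_{3R}(x_0),[0,1])$ with $\chi=1$ on $B_{2R}(x_0)$ and $|\nabla\chi|\le C/R$. We may assume that $\mu:=\chi\|V\|$ is not zero. By \eqref{eq:divV} the pair $(\mu,\sigma)$ is admissible, the values of $\sigma$ outside $\spt\chi$ being irrelevant, and
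\[
\mu(\R^n)+R\|h\|\le C\,m(x_0,R),\qquad m(x_0,R):=\big(\|V\|+R|\delta_FV|\big)(B_{3R}(x_0)).
\]
Let $\DD_{x_0,R}$ be its remainder. By Lemma~\ref{l:comp} we have $\MM_p(R)\le CR^{-dp}\mu(\R^n)^q$, so \eqref{eq:int} gives
\begin{equation}\label{eq:loc}
\int_0^R\DD_{x_0,R}(r)\,\frac{dr}r\le CR^{-dp}\,m(x_0,R)^q .
\end{equation}
If $|x-x_0|\le R$ and $r\le R$, then $\mu$ and $\|V\|$ agree on $B_r(x)$. Hence (i) follows from \eqref{eq:bint} and \eqref{eq:loc}. For autonomous $F$ one set $\KK$ serves for all balls, and the last term in \eqref{eq:divV} vanishes. In that case $R$ need not be small, and the constants depend only on $F$.

\smallskip\noindent
\emph{Step 2: decay on the set of non-flat points.} Fix $\delta\in(0,1)$ and $r_0\le R_0$, and let
\[
Y:=\{x\in K:\ \beta(x,r)\ge\delta\text{ for all }r\le r_0\}.
\]
For $r,R\le r_0$ define
\[
a(r):=\sup\sum_ir^{-dp}\,\|V\|(B_r(x_i))^q,\qquad \Phi(R):=\int_0^Ra(r)\,\frac{dr}r ,
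\]
where the supremum runs over all $r$-separated sets $\{x_i\}\subset Y$. The function $a$ is lower semicontinuous, so $\Phi$ is well defined. If $r\le s\le 6r$, an $r$-separated set is the union of at most $C(n)$ sets that are $s$-separated. Thus, if also $s\le r_0$,
\begin{equation}\label{eq:split}
\sum_ir^{-dp}\,\|V\|(B_s(x_i))^q\le C\,a(s)\qquad\text{for every $r$-separated }\{x_i\}\subset Y .
\end{equation}

Let $\{y_j\}$ be a maximal $R$-separated subset of $Y$. The closed balls of radius $R$ about these points cover $Y$. Applying \eqref{eq:bsum} in each of them gives $\delta^2a(r)\le C\sum_j\DD_{y_j,R}(r)$ for $r\le R$. By \eqref{eq:loc},
\[
\delta^2\,\Phi(R)\le C\sum_jR^{-dp}\,m(y_j,R)^q<\infty .
\]
Now let $6R\le r_0$, and denote by $C'$ constants that may depend on $V$, $\delta$ and $r_0$. The balls $B_{3R}(y_j)$ have bounded overlap, so the first variation contributes at most $C'R^{q-dp}\le C'R^{1/2}$ to the sum. By \eqref{eq:split} the mass contributes at most $Ca(s)$, for every $s\in[3R,6R]$. Averaging in $s$ we obtain
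\[
\delta^2\,\Phi(R)\le C_1\big(\Phi(6R)-\Phi(R)\big)+C'R^{1/2},
\]
where $C_1\ge1$ depends only on $F$ and $K$. Define $\alpha$ by $6^\alpha=1+\delta^2/C_1$. Then $c\delta^2\le\alpha\le\log2/\log6<\frac12$, and
\[
\Phi(R)\le6^{-\alpha}\,\Phi(6R)+C'R^{1/2}.
\]
Iteration gives $\Phi(R)\le C'R^\alpha$. By \eqref{eq:split} we have $a(r)\le Ca(s)$ for $s\in[r,2r]$, and therefore
\begin{equation}\label{eq:decay}
a(r)\le C\,\Phi(2r)\le C'r^\alpha\qquad\text{for }2r\le r_0 .
\end{equation}

\smallskip\noindent
\emph{Step 3: proof of} (ii). For $\theta>0$ let $Y_{r,\theta}:=\{x\in Y:\Theta(x,r)\ge\theta\}$. By \eqref{eq:decay} an $r$-separated subset of $Y_{r,\theta}$ has at most $C'\theta^{-q}r^{\alpha-d}$ points. So $Y_{r,\theta}$ is covered by that many closed balls of radius $r$. It follows that the set of points lying in $Y_{2^{-j},\theta}$ for infinitely many $j$ is $\HH^s$-null for every $s>d-\alpha$. Every point of the set in (ii) belongs to one of these sets, for some rational $r_0$ and $\theta$. Since $\alpha$ depends on neither $r_0$ nor $\theta$, the proof is complete.
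\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Under the hypotheses of (i), Theorem~\ref{t:beta}(i) gives
\[
\int_{B_R(x_0)}\int_0^R\beta(x,r)^2\,\frac{dr}r\,d\|V\|(x)\le C(F,\Lambda)\,R^d
\]
for all $x_0\in\spt\|V\|$ and $R>0$. For an Ahlfors regular measure this Carleson condition implies uniform rectifiability of the support \cite{DS}.

For (ii) we claim that there is $\delta=\delta(F,\eta)\in(0,1)$ with the following property. If $V$ is integral in $B_1$, $\delta_FV=0$, $\Theta(0,1)\le2-\eta$ and $\beta(0,1)\le2\delta$, then $0\notin\Sing V$. Granting this, each point of the set in (ii) satisfies $\liminf_{r\to0}\beta\ge2\delta$, by scaling, and has positive density by \eqref{eq:lower}. Theorem~\ref{t:beta}(ii) then gives the result.

Suppose that the claim fails. Then there are varifolds $V_k$ as above with $0\in\Sing V_k$ and $\beta_{V_k}(0,1)\to0$. A subsequence converges in $B_1$ to a varifold $V=\|V\|\otimes\lambda_x$, which satisfies $\delta_FV=0$ and is supported in an affine $d$-plane $S$. By \eqref{eq:lower} we have $0\in\spt\|V\|$, so $S$ is linear.

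Testing with $g(x)=\varphi(x)(x\cdot\nu)e$, where $\nu\in S^\perp$ and $e\in\R^n$, we find $S^\perp\subset\Ker A(\lambda_x)$ for $\|V\|$-almost every $x$. By the atomic condition $\lambda_x$ is a Dirac mass, and by \eqref{eq:B} it is $\delta_S$. Testing with fields that take values in $S$, and using \eqref{eq:B} again, we get $\|V\|=\theta\,\HH^d\res(S\cap B_1)$ for a constant $\theta\in(0,2-\eta]$.

The constant $\theta$ is an integer, by Allard's argument \cite{All86}. Indeed, apply Lemma~\ref{l:const} to $\chi V_k$, where $\chi$ is a cutoff function equal to $1$ on $B_{1/2}$. The part of $\chi\|V_k\|$ that lies outside $B_{1/2}$ and projects into $S\cap B_{1/4}$ has vanishing mass. So the projections of $\|V_k\|\res B_{1/2}$ converge to $\theta\HH^d$ in total variation on $S\cap B_{1/4}$. The same is true if $V_k$ is first weighted by the Jacobian of the projection, because $\int_{B_{1/2}\times G(n,d)}|T-S|\,dV_k\to0$. By the area formula the weighted projections have integer densities. Hence $\theta$ is an integer, and so $\theta=1$.

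Theorem~\ref{t:eps} now applies to $V_k$ for large $k$. This contradicts $0\in\Sing V_k$.
\end{proof}

\section{Proof of Theorem \ref{t:convex}}

\begin{proof}[Proof of Theorem \ref{t:convex}]
\emph{Step 1: $d=1$ and $d=n-1$.} By \eqref{eq:B} the trace of $A(\lambda)$ is positive, which settles $d=1$. For $d=n-1$ we use the computation in \cite[Section 5]{DDG}. Write $F(\nu^\perp)=G(\nu)$, where $G$ is a norm, and regard $\lambda$ as a measure on unit normals. Then $B_F(\nu^\perp)=G(\nu)\Id-\nu\otimes\nabla G(\nu)$. If $e$ is a unit vector in $\Ker A(\lambda)$, then
\[
0=\nabla G(e)\cdot A(\lambda)e=\int\big[G(e)G(\nu)-(\nabla G(e)\cdot\nu)(\nabla G(\nu)\cdot e)\big]\,d\lambda(\nu).
\]
The integrand is continuous, and it is nonnegative because $G$ is a norm. So it vanishes on $\spt\lambda$. Fix $\nu\in\spt\lambda$. The odd continuous function $e\mapsto\nabla G(e)\cdot\nu$ then has no zero on the unit sphere of $\Ker A(\lambda)$. This forces $\dim\Ker A(\lambda)\le1$.

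\smallskip\noindent
\emph{Step 2: surfaces in $\R^4$.} Let $e_0,\dots,e_3$ be the standard basis, and write $2$-vectors as
\[
\xi=\sum_{i=1}^3a_i\,e_0\wedge e_i+b_1\,e_2\wedge e_3+b_2\,e_3\wedge e_1+b_3\,e_1\wedge e_2 .
\]
Such a vector is simple if and only if $\sum a_ib_i=0$. Let $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1)$. Let $\theta_1=\theta_2=1$, define $\theta_3>1$ by $\sinh2\theta_3=2\sinh2$, and set
\[
\tau:=\frac{1+\sum\sinh^2\theta_i}{\sum\sinh\theta_i\cosh\theta_i}.
\]
We have $0<\tau<1$, because
\[
\sum_i\sinh\theta_i\,(\cosh\theta_i-\sinh\theta_i)=\sum_i\frac{1-e^{-2\theta_i}}2\ge\frac32\,(1-e^{-2})>1 .
\]
Hence
\[
\|\xi\|^2:=\sum_i\big(a_i^2+b_i^2+2\tau\epsilon_ia_ib_i\big)
\]
is a positive definite quadratic form. Let $F$ be its integrand. The $2$-vector $\xi$ with $a_i=\cosh\theta_i$ and $b_i=-\epsilon_i\sinh\theta_i$ is simple, by the choice of $\theta_3$. Let $T$ be its plane.

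By the definition of the first variation,
\begin{equation}\label{eq:Bnorm}
|\xi|\;B_F(T):X=\frac d{ds}\Big|_{s=0}\big\|\Lambda_2(\Id+sX)\,\xi\big\|\qquad\text{for every matrix }X .
\end{equation}
Take $X=e_i\otimes e_i$ with $i\in\{1,2,3\}$. The map $\Id+sX$ multiplies $a_i$, and the two coordinates $b_j$ with $j\ne i$, by $1+s$. It fixes the other coordinates. Therefore
\begin{align*}
|\xi|\,\|\xi\|\,B_F(T)_{ii}&=a_i(a_i+\tau\epsilon_ib_i)+\sum_{j\ne i}b_j(b_j+\tau\epsilon_ja_j)\\
&=1+\sum_j\sinh^2\theta_j-\tau\sum_j\sinh\theta_j\cosh\theta_j=0 .
\end{align*}

Let $\mathcal G$ be the group of diagonal matrices with entries $\pm1$ and determinant $1$. Each $O\in\mathcal G$ multiplies $a_i$ and $b_i$ by the same sign. So it preserves $F$, and $B_F(O(T))=O\,B_F(T)\,O$. Let $\lambda$ be the average of the Dirac masses at the planes $O(T)$. Averaging over $\mathcal G$ removes the entries off the diagonal, so by \eqref{eq:B}
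\[
A(\lambda)=2F(T)\,e_0\otimes e_0 .
\]
This matrix has rank one.

\smallskip\noindent
\emph{Step 3: $2\le d\le n-2$.} We take a product, as in \cite{JKL}. Split $\R^n=\R^4\oplus\R^{d-2}\oplus\R^{n-d-2}$, and let $\zeta$ be a unit $(d-2)$-vector of the second factor. Give $\Lambda_2\R^4\wedge\zeta$ the inner product of Step~2, give its Euclidean orthogonal complement in $\Lambda_d\R^n$ the Euclidean inner product, and declare the two subspaces orthogonal.

Let $X$ be a matrix with diagonal blocks $X_1,X_2,X_3$, and let $\xi\in\Lambda_2\R^4$. To first order in $s$, the component of $\Lambda_d(\Id+sX)(\xi\wedge\zeta)$ in the first subspace is
\[
(1+s\tr X_2)\,\big(\Lambda_2(\Id+sX_1)\,\xi\big)\wedge\zeta .
\]
The other component is $O(s)$, so it does not affect the derivative of the norm. By the analogue of \eqref{eq:Bnorm}, the average of $B_F$ over the planes $O(T)\oplus\R^{d-2}$ is block diagonal, with blocks $2F(T)\,e_0\otimes e_0$, $F(T)\Id$ and $0$. Its rank is $d-1$.
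\end{proof}

\end{document}
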